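\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\def\S{\mathbb S}
\def\C{\mathbb C}
\def\E{\mathbb E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\allowdisplaybreaks

\subjclass[2020]{53C43, 53C42, 53C20}
\title[Instability in pinched manifolds]{On instability of harmonic maps and minimal submanifolds in pinched manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a simply connected $3/10$-pinched manifold of large dimension $n$, every nonconstant harmonic map from a closed manifold and every closed minimal surface is unstable, with Morse index at least a fixed multiple of $n$. The pinching constant predicted by the Lawson--Simons conjecture is $1/4$. We reach every constant above $1/4$ for harmonic maps whose energy is spread over sufficiently many directions, in particular for the identity map in large dimensions. A linear index bound also holds for minimal submanifolds of dimension up to a fixed multiple of $n$ under $4/9$-pinching.
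\end{abstract}

\maketitle

\section{Introduction}

A basic question on the second variation is how much positive curvature is needed to rule out stable critical points of area and energy. The round sphere $\S^n$ contains no closed stable minimal submanifold \cite{Si}, and for $n\geq3$ it receives no nonconstant stable harmonic map \cite{Le}. Other metrics behave differently. Sufficiently collapsed Berger spheres contain stable minimal submanifolds \cite{Zi}, \cite{TU}. Chen and Huang \cite{CH} found stable toric fibres in Hopf manifolds $\S^{2m-1}\times\S^1$ with suitable Hermitian metrics, although the standard product metric admits none.

Throughout the paper, $M$ is a closed simply connected Riemannian manifold of dimension $n$. It is called \emph{$\delta$-pinched} if its sectional curvature satisfies $\delta\leq K\leq 1$ everywhere. Lawson and Simons \cite[p.438]{LS} conjectured that $M$ contains no stable minimal submanifold when $\delta>1/4$. The same has been conjectured for nonconstant harmonic maps into $M$ (cf.\ \cite{HaW}). Complex submanifolds of $\C P^m$ show that neither statement can hold for $\delta=1/4$.

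Minimal $2$-spheres are known to be unstable for $\delta>1/4$ by Aminov \cite{Am}, and Micallef and Moore \cite{MM} proved that their index grows linearly with $n$. These arguments rely on holomorphic sections. For oriented surfaces of higher genus, Li and Wang \cite{LW} recently proved instability after passing to a finite cover. There are also results for special metrics, namely hypersurfaces of Euclidean space \cite{SX}, \cite{HW} and conformally round spheres \cite{FT}. For general metrics, Howard \cite{Ho} obtained pinching constants that tend to $1$ as $n\to\infty$. Okayasu \cite{Ok} obtained a constant near $0.83$ for harmonic maps, independent of $n\geq 3$. The constant $0.77$ was stated for minimal submanifolds in \cite{SX}, but Franz and Trinca \cite{FT} report that they could not verify one step of the proof.

In this paper, we show that in large dimensions the pinching can be brought close to the conjectured value, with no assumption on the topology of the domain and no further assumption on the metric. Let $i_E$ and $i_A$ denote the Morse indices for energy and area. Our main result concerns harmonic maps and minimal surfaces:

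\begin{theo}\label{main1}
There are universal constants $n_0$ and $c>0$ such that the following holds whenever $M$ is $\frac{3}{10}$-pinched and $n\geq n_0$.

(1) Every nonconstant harmonic map from a closed Riemannian manifold of any dimension into $M$ has $i_E\geq cn$.

(2) Every closed minimal surface in $M$, possibly branched or nonorientable, has $i_A\geq cn$.

\noindent In particular, none of them is stable.
\end{theo}

The threshold $1/4$ itself appears when the energy is spread over many directions. We write $|df|$ for the Hilbert--Schmidt norm and $\|df\|$ for the operator norm.

\begin{theo}\label{main2}
Let $M$ be $\delta$-pinched with $\delta>1/4$, and let $f$ be a nonconstant harmonic map from a closed Riemannian manifold into $M$. If
\begin{equation}\label{rank}
|df|^2\geq\frac{7\sqrt\delta}{2\sqrt\delta-1}\,\|df\|^2
\end{equation}
at every point, then $f$ is unstable. In particular, the identity map of $M$ is unstable when $n\geq7$ and $\delta\geq(2-7/n)^{-2}$.
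\end{theo}

The last constant tends to $1/4$. This limit is optimal because the identity map of $\C P^m$ is stable. For minimal submanifolds of higher dimension, we have

\begin{theo}\label{main3}
Let $\Sigma$ be a closed immersed minimal submanifold of $M$ of dimension $k\geq1$.

(1) There is a universal $c>0$ such that $i_A\geq cn$ if $M$ is $\frac49$-pinched and $k\leq cn$.

(2) For every $\theta\in(0,1)$ there are $\delta<1$, $n_0$ and $c>0$, depending only on $\theta$, such that $i_A\geq cn$ if $M$ is $\delta$-pinched, $n\geq n_0$ and $k\leq\theta n$.
\end{theo}

These results do not settle the Lawson--Simons conjecture. Even for surfaces they leave open the range $1/4<\delta<3/10$ and the dimensions below $n_0$. The constant $n_0$ is effective but large.

Like Howard \cite{Ho}, we use gradients of functions of the distance to a point $x$ and average over $x$. The loss in large dimensions is avoided by combining three observations. First, distances concentrate in the sense of Gromov and Milman \cite{GM}, so at each point of $M$ only one radius matters. Second, after its mean is subtracted, the gradient is almost orthogonal to any prescribed vector, while the geodesic flow and Toponogov's theorem keep its length bounded below. Third, two-sided Hessian comparison bounds the \emph{square} of the Hessian by an expression \emph{linear} in the Hessian, and a linear expression can be absorbed by the first variation formula.

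The vector fields are constructed in Section 2, and Theorems \ref{main1} and \ref{main2} are proved in Section 3. Section 4 treats Theorem \ref{main3}. The Appendix contains a counting lemma and an application to $M\times\S^1$.

\section{Construction of a family of vector fields on $M$}

From now on we rescale the metric $g$ so that
\begin{equation}\label{pinch}
1\leq K\leq\kappa^2,\qquad \kappa=\delta^{-1/2}<2.
\end{equation}
By Klingenberg's theorem \cite{Kl}, \cite{CG}, the injectivity radius of $M$ is at least
$$
\iota=\pi/\kappa>\pi/2 .
$$
This is the only place where simple connectivity is used. Our sign convention is that $R(X,Y,X,Y)$ is the sectional curvature for orthonormal $X,Y$. All domains are connected. \emph{The constants in $O(\cdot)$ depend only on $\kappa$.} In particular, they do not depend on $n$, on $M$, or on the map under consideration.

\subsection{The second variation along ambient vector fields}

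Let $f:\Sigma\to M$ be a nonconstant harmonic map from a closed manifold. Choose a measurable orthonormal frame $\{e_i\}$ on $\Sigma$ and put $\xi_i=df(e_i)$. Define a probability measure $\mu$ on the unit tangent bundle $UM$ by
$$
\int h(e)\,d\mu=\Big(\int_\Sigma|df|^2\Big)^{-1}\int_\Sigma\ \sum_{\xi_i\neq0}|\xi_i|^2\,h\Big(\frac{\xi_i}{|\xi_i|}\Big).
$$
Since the first variation of energy vanishes,
\begin{equation}\label{first}
\int\langle\nabla_eX,e\rangle\,d\mu=0
\end{equation}
for every smooth vector field $X$ on $M$. For a vector field $V$ on $M$, the index form of the energy along $V\circ f$ is
\begin{equation}\label{energy}
I_E(V)=Q(V)\int_\Sigma|df|^2,\qquad Q(V):=\int\left\{|\nabla_eV|^2-R(V,e,V,e)\right\}d\mu .
\end{equation}

A minimal immersion of a $k$-manifold is harmonic for the induced metric, and we then identify $e_i$ with $\xi_i$. The second variation of area along $V$ is (cf.\ \cite{LS})
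\begin{equation}\label{area}
I_A(V)=I_E(V)+\int_\Sigma\Big\{(\dv_\Sigma V)^2-\frac12\sum_{i,j}\big(\langle\nabla_{e_i}V,e_j\rangle+\langle\nabla_{e_j}V,e_i\rangle\big)^2\Big\},
\end{equation}
where $\dv_\Sigma V=\sum_i\langle\nabla_{e_i}V,e_i\rangle$. It depends only on the normal part of $V$ along $\Sigma$. The formula also holds for branched minimal surfaces. When $k=2$ the last integrand is nonpositive, so we have the known comparison (cf.\ \cite{EM})
\begin{equation}\label{compare}
I_A(V)\leq I_E(V).
\end{equation}
A space of ambient fields on which $I_E$ or $I_A$ is negative definite injects into the corresponding space of variations of $f$. Hence its dimension is a lower bound for the index.

\subsection{Distance functions}

For $x\in M$ let $r=r_x=d(x,\cdot)$ and $S=\nabla^2r$. Where $0<r<\iota$, we have $S\nabla r=0$, and the Hessian comparison theorem gives
\begin{equation}\label{hessian}
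\kappa\cot\kappa r\leq S\leq\cot r\qquad\text{on }(\nabla r)^\perp .
\end{equation}
Fix numbers $\pi/2<r_1<r_2<\iota$ and a smooth function $\phi$ on $[0,\infty)$ that equals $\cos$ on $[0,r_1]$ and is constant on $[r_2,\infty)$. These choices depend only on $\kappa$. Set
$$
u_x=\phi(r_x),\qquad B_x=\nabla^2u_x+u_x\,g .
$$
The function $u_x(y)$ is smooth on $M\times M$. By \eqref{hessian}, the quantities $|u_x|$, $|\nabla u_x|$ and $\|B_x\|$ are $O(1)$.

Where $0<r\leq r_1$, we have $B_x\nabla r=0$, and $B_x=\sin r\,(\cot r-S)$ on $(\nabla r)^\perp$. Thus $0\leq B_x\leq\lambda(r)$ there, with
$$
\lambda(r)=\cos r-\kappa\sin r\cot\kappa r .
$$
It follows that
\begin{equation}\label{square}
|B_xe|^2\leq\lambda(r)\langle B_xe,e\rangle\qquad\text{for }0<r\leq r_1 .
\end{equation}

\subsection{Concentration}

Let $\nu$ be the volume measure of $M$, normalized to have mass one. We regard $x$ as a random point with law $\nu$ and write $\E$ for the expectation. By Lichnerowicz's theorem the first nonzero eigenvalue of $M$ is at least $n$. Hence every Lipschitz function $h$ satisfies
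\begin{equation}\label{poincare}
\E\,(h-\E h)^2\leq \mathrm{Lip}(h)^2/n .
\end{equation}

We also need a random pair of points. Choose $v\in UM$ according to the normalized Liouville measure, let $x$ be its foot point, and let $x'=\exp_x(\iota v)$. The geodesic flow preserves the Liouville measure, and geodesics of length $\iota$ are minimizing. Therefore
\begin{equation}\label{pair}
x\text{ and }x'\text{ both have law }\nu,\qquad d(x,x')=\iota .
\end{equation}

For $y\in M$, define $\rho=\rho(y)$ by $\nu(B(y,\rho))=1/2$.

\begin{lem}\label{radius}
For every $y\in M$,
$$
\iota/2\leq\rho\leq\pi/2\qquad\text{and}\qquad \E\,(r_x(y)-\rho)^2\leq 2/n .
$$
\end{lem}

\begin{proof}
The Bishop--Gromov inequality gives $\nu(B(y,\pi/2))\geq1/2$. The open ball $B(y,\iota/2)$ never contains both $x$ and $x'$, so its measure is at most $1/2$ by \eqref{pair}. This proves the first assertion.

By \eqref{poincare}, the variance of $x\mapsto r_x(y)$ is at most $1/n$. The median $\rho$ differs from the mean by at most the standard deviation, and the second assertion follows.
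\end{proof}

We call $x$ \emph{good} for $y$ if $\iota/4\leq r_x(y)\leq r_1$. Two consequences of Lemma \ref{radius} will be used repeatedly. The points that are not good have measure $O(1/n)$. On the good set, replacing $r$ by $\rho$ in a fixed smooth function on $(0,\iota)$ causes an error $O(n^{-1/2})$ in $L^1(\nu)$.

Define the smooth function $\bar u=\E u_x$ on $M$, and for $e\in UM$ put
\begin{equation}\label{zeta}
\zeta=\zeta(e)=\E\langle B_xe,e\rangle=\nabla^2\bar u(e,e)+\bar u .
\end{equation}
Since $B_x\geq0$ on the good set, we have
\begin{equation}\label{mean}
\bar u=\cos\rho+O(n^{-1/2}),\qquad -O(1/n)\leq\zeta\leq O(1).
\end{equation}

\subsection{The centred gradient fields}

Set
$$
W_x=\nabla u_x-\nabla\bar u,\qquad N=\E|W_x|^2 .
$$
Then $N$ is a smooth function on $M$, and $N=O(1)$.

\begin{prop}\label{fields}
For every $y\in M$ and every unit vector $e\in T_yM$,

(1) $\E\langle W_x,e\rangle^2=O(1/n)$;

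(2) $N(y)\geq\sin^2(\iota/2)-O(1/n)$;

(3) $\E|\nabla_eW_x|^2\leq\lambda(\rho)\zeta-\zeta^2+O(n^{-1/2})$.
\end{prop}

\begin{proof}
(1) Let $h(x)=\langle\nabla u_x(y),e\rangle$, and let $\Phi(\xi)=\phi(|\xi|)$ on $T_yM$. The function $h$ vanishes outside $B(y,r_2)$, and on $B(y,\iota)$ it equals $-(\partial_e\Phi)\circ\exp_y^{-1}$. The eigenvalues of the Hessian of $\Phi$ are $\phi''(|\xi|)$ and $\phi'(|\xi|)/|\xi|$, which are $O(1)$. By Rauch's theorem,
$$
\|d\exp_y^{-1}\|\leq\frac{\kappa r_2}{\sin\kappa r_2}\qquad\text{on }B(y,r_2).
$$
Hence $\mathrm{Lip}(h)=O(1)$, and (1) follows from \eqref{poincare}.

(2) Take $x,x'$ as in \eqref{pair} and suppose that both are good for $y$. Let $r,r'$ be their distances from $y$, and let $\vartheta$ be the angle at $y$ between the minimizing geodesics to them. Toponogov's theorem for $K\geq1$ gives
$$
\cos\iota\geq\cos r\cos r'+\sin r\sin r'\cos\vartheta=u_xu_{x'}+\langle\nabla u_x,\nabla u_{x'}\rangle
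$$
at $y$. Since $u_x^2+|\nabla u_x|^2=u_{x'}^2+|\nabla u_{x'}|^2=1$ there, this says that
$$
(u_x-u_{x'})^2+|W_x-W_{x'}|^2\geq2-2\cos\iota=4\sin^2(\iota/2).
$$
Both points are good with probability $1-O(1/n)$. By \eqref{poincare} and \eqref{pair}, we also have $\E(u_x-u_{x'})^2\leq4\E(u_x-\bar u)^2=O(1/n)$. Therefore
$$
4N\geq\E|W_x-W_{x'}|^2\geq4\sin^2(\iota/2)-O(1/n).
$$

(3) We have $\nabla_eW_x=B_xe-\E B_xe-(u_x-\bar u)e$. The last term has norm $O(n^{-1/2})$ in $L^2(\nu)$, so
$$
\E|\nabla_eW_x|^2=\E|B_xe|^2-|\E B_xe|^2+O(n^{-1/2}).
$$
Applying \eqref{square} on the good set and replacing $r$ by $\rho$, we get
$$
\E|B_xe|^2\leq\lambda(\rho)\zeta+O(n^{-1/2}).
$$
Finally, $|\E B_xe|^2\geq\langle\E B_xe,e\rangle^2=\zeta^2$.
\end{proof}

\section{Instability of harmonic maps and minimal surfaces}

\subsection{Index estimate under $3/10$-pinching}

In this subsection $\kappa^2=10/3$. The value of $\kappa$ enters through the following elementary inequalities.

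\begin{lem}\label{numerical}
We have $\sin^2(\iota/2)>4/7$. Moreover, let $\rho\in[\iota/2,\pi/2]$ and $w_0=\cos\rho+\frac1{14}$. Then for all $z\geq0$,
\begin{equation}\label{quadratic}
w_0\big(\lambda(\rho)z-z^2\big)-\frac47\Big(z+\frac1{14}\Big)\leq-\frac1{1568}.
\end{equation}
\end{lem}

\begin{proof}
Let $\eta=\iota-\pi/2=\pi(\sqrt{3/10}-1/2)$. Then $0.147<\eta<0.16$, so $\eta>\sin\eta>1/7$. Hence $\sin^2(\iota/2)=(1+\sin\eta)/2>4/7$.

Put $t=\pi/2-\rho\geq0$. Then $\kappa(t+\eta)=\pi-\kappa\rho$ lies in $(0,\pi/2]$. On this interval $0\leq\cot a\leq1/a-a/3$. Since $\kappa^2\geq3$ and $\cos\rho=\sin t\leq t$, we obtain
\begin{align*}
\lambda(\rho)&=\sin t+\kappa\cos t\,\cot\big(\kappa(t+\eta)\big)\leq t+\frac1{t+\eta}-(t+\eta)\\
&\leq\frac1{\cos\rho+1/7}-\frac17 .
\end{align*}
Write $w_0=s^2/14$ with $s\geq1$, so that $\cos\rho+1/7=(1+s^2)/14$. Then
$$
7w_0\lambda(\rho)-4\leq3-\frac7{1+s^2}-\frac{s^2}{14}.
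$$
The identity $175-(91-28s)(1+s^2)=7(s-2)^2(4s+3)$ shows that $7/(1+s^2)\geq(91-28s)/25$. Therefore
$$
7w_0\lambda(\rho)-4-\frac{3s}4\leq-\frac{16}{25}+\frac{37}{100}s-\frac{s^2}{14}\leq-\frac{16}{25}+\frac72\Big(\frac{37}{100}\Big)^2<0 .
$$
Thus the left side of \eqref{quadratic} is at most
$$
\frac3{28}\,sz-\frac1{14}(sz)^2-\frac2{49}\leq\frac9{224}-\frac2{49}=-\frac1{1568},
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $f$ be a nonconstant harmonic map, with $\mu$ and $Q$ as in Section 2.1. We use the vector fields
$$
V_x=wW_x,\qquad w=\bar u+\frac1{14}.
$$
Denote the derivative of a function in the direction $e$ by a subscript. Then
\begin{align*}
\E|\nabla_eV_x|^2&=w^2\,\E|\nabla_eW_x|^2+w_e^2N+ww_eN_e,\\
\langle\nabla_e(wN\nabla w),e\rangle&=w_e^2N+ww_eN_e+wN\,\nabla^2w(e,e).
\end{align*}
Apply \eqref{first} to $X=wN\nabla w$ and use \eqref{zeta}. This gives
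\begin{equation}\label{gradient term}
\int\E|\nabla_eV_x|^2\,d\mu=\int\left\{w^2\,\E|\nabla_eW_x|^2-wN(\zeta-\bar u)\right\}d\mu .
\end{equation}
On the other hand, $K\geq1$ and Proposition \ref{fields}(1) imply
\begin{equation}\label{curvature term}
\E\,R(V_x,e,V_x,e)\geq w^2\,\E\big(|W_x|^2-\langle W_x,e\rangle^2\big)=w^2N-O(1/n).
\end{equation}
Note that $w-\bar u=1/14$. Combining \eqref{gradient term}, \eqref{curvature term} and Proposition \ref{fields}(3), we obtain
\begin{equation}\label{trace}
\E\,Q(V_x)\leq\int w\Big\{w\big(\lambda(\rho)\zeta-\zeta^2\big)-N\Big(\zeta+\frac1{14}\Big)\Big\}\,d\mu+O(n^{-1/2}).
\end{equation}

For large $n$ we have $w\geq1/15$ and $\zeta+1/14>0$ by \eqref{mean}. We also have $N\geq4/7$ by Proposition \ref{fields}(2) and Lemma \ref{numerical}. So $N$ may be replaced by $4/7$ in \eqref{trace}. By \eqref{mean} again, replacing $w$ by $w_0$ and $\zeta$ by $\max(\zeta,0)$ inside the braces costs $O(n^{-1/2})$. Now \eqref{quadratic} yields
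$$
\E\,Q(V_x)\leq-\frac1{15\cdot1568}+O(n^{-1/2}).
$$
Hence $\E\,Q(V_x)<-\varepsilon$ for $n\geq n_0$, where $\varepsilon>0$ and $n_0$ are universal.

Furthermore, $\E\langle V_x,e\rangle^2=O(1/n)$ for all $e\in UM$, and $Q(V)\geq-4\sup|V|^2$ for every $V$. By Lemma \ref{count} in the Appendix, $Q$ is negative definite on a space of dimension at least $cn$. Assertion (1) follows from \eqref{energy}. A branched minimal surface is a nonconstant conformal harmonic map, so (2) follows from \eqref{compare}.
\end{proof}

\subsection{The threshold $1/4$}

Now let $\kappa\in[1,2)$ be arbitrary. Under the condition \eqref{rank}, a single distance function suffices.

\begin{proof}[Proof of Theorem \ref{main2}]
Choose $x$ in the image of $f:\Sigma\to M$ and let $r=r_x$. For $0<r<\iota$ put
$$
\alpha=\kappa\cot\kappa r,\qquad\beta=\cot r,\qquad m=-\alpha\beta,\qquad\psi=\sin r\,\sin\kappa r .
$$
Direct computation gives
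\begin{equation}\label{psi}
\psi'=(\alpha+\beta)\psi,\qquad\psi''=-(1+\kappa^2+2m)\psi .
\end{equation}

We claim that $m\leq\kappa-1$. Outside the interval $(\iota/2,\pi/2)$ we have $m\leq0$. Inside it, put $t=\pi/2-r$ and $s=\iota-r$, so that $0<t<s<\iota/2$. Then
$$
m=\tan t\cdot\kappa\cot\kappa s\leq\frac{\tan t}{\tan s}\leq\frac ts=1-\frac{\iota-\pi/2}{s}\leq\frac\pi\iota-1=\kappa-1,
$$
which proves the claim.

Define $V=\psi\nabla r$ and $X=\psi\psi'\nabla r$ on $\{0<r<\iota\}$, and extend both by zero. Let $\xi$ be a tangent vector at a point of this open set, and let $a=\langle\xi,\nabla r\rangle$. By \eqref{hessian}, $(S-\alpha)(\beta-S)\geq0$ on $(\nabla r)^\perp$. Hence
$$
|\nabla_\xi V|^2=(\psi')^2a^2+\psi^2|S\xi|^2\leq(\psi')^2a^2+\psi^2\big((\alpha+\beta)\langle S\xi,\xi\rangle+m(|\xi|^2-a^2)\big).
$$
By \eqref{psi} and \eqref{pinch},
\begin{align*}
\langle\nabla_\xi X,\xi\rangle&=\big((\psi')^2-(1+\kappa^2+2m)\psi^2\big)a^2+\psi^2(\alpha+\beta)\langle S\xi,\xi\rangle,\\
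R(V,\xi,V,\xi)&\geq\psi^2(|\xi|^2-a^2).
\end{align*}
The terms containing $S$ cancel, and we get
\begin{equation}\label{pointwise}
\begin{split}
|\nabla_\xi V|^2-R(V,\xi,V,\xi)-\langle\nabla_\xi X,\xi\rangle
&\leq\psi^2\big((2+\kappa^2+m)a^2-(1-m)|\xi|^2\big)\\
&\leq\psi^2\big((1+\kappa+\kappa^2)a^2-(2-\kappa)|\xi|^2\big).
\end{split}
\end{equation}

The sections $V\circ f$ and $X\circ f$ are continuous and vanish outside $U=\{0<r\circ f<\iota\}$. Their derivatives are bounded in $U$, because $\psi\|S\|$ is bounded by \eqref{hessian}. Thus they are Lipschitz, with derivative zero almost everywhere outside $U$. The first and second variation formulas extend to such sections by approximation in $W^{1,2}$.

Take $\xi=df(e_i)$ in \eqref{pointwise}, sum over $i$, and integrate over $U$. The term with $X$ integrates to zero. By \eqref{rank},
$$
\sum_i\langle df(e_i),\nabla r\rangle^2\leq\|df\|^2\leq\frac{2-\kappa}7\,|df|^2 .
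$$
Therefore
$$
I_E(V)\leq-(2-\kappa)\Big(1-\frac{1+\kappa+\kappa^2}7\Big)\int_U\psi^2|df|^2 .
$$
Both factors in front of the integral are positive, since $\kappa<2$. The function $r\circ f$ vanishes somewhere but not identically, so $df$ does not vanish identically on $U$. Hence $I_E(V)<0$, and a smooth approximation of $V\circ f$ shows that $f$ is unstable.

For the identity map, \eqref{rank} reads $n(2-\kappa)\geq7$. This gives the last assertion.
\end{proof}

\section{Generalization to minimal submanifolds of higher dimension}

When $k\geq3$ the comparison \eqref{compare} fails, and Proposition \ref{fields} does not make the term $(\dv_\Sigma V)^2$ in \eqref{area} small. We therefore replace the gradient fields by radially parallel fields, and keep a weight built from $\bar u$.

\subsection{Radially parallel fields}

Let $\gamma:[0,r]\to M$ be a unit speed geodesic from $x$ to $y$ with $0<r<\iota$, and let $e\in T_yM$ be a unit vector. Let $J$ be the Jacobi field along $\gamma$ with $J(0)=0$ and $J(r)=e-\langle e,\gamma'\rangle\gamma'$. Set
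$$
L=L_x(e)=\int_0^r|J|\,dt,\qquad h(t)=\frac{\kappa\sin t}{\sin\kappa t}.
$$
Note that $h(0)=1$ and $h'/h=\cot t-\kappa\cot\kappa t\geq0$.

\begin{lem}\label{jacobi}
We have $L\leq\kappa^{-1}\tan(\kappa r/2)$. If $r\leq r_1$, then also
\begin{equation}\label{L}
L^2\leq\frac{1-\cos r}{1+\cos r}\,\big(1+2h(r)\langle B_xe,e\rangle\big).
\end{equation}
\end{lem}

\begin{proof}
Since $J'=SJ$, the quotient $|J(t)|/\sin\kappa t$ is nondecreasing by \eqref{hessian}. So $|J(t)|\leq\sin\kappa t/\sin\kappa r$, and integration gives the first bound.

Let $D=\cot t-S$ on $(\gamma')^\perp$, so that $0\leq D\leq h'/h$. Put
$$
F(t)=\langle DJ,J\rangle=\cot t\,|J|^2-\langle J',J\rangle\geq0 .
$$
The Jacobi equation gives
$$
F'=R(J,\gamma',J,\gamma')-|J|^2-|DJ|^2\geq-\frac{h'}hF .
$$
Thus $hF$ is nondecreasing, and for $t\leq r$,
$$
F(t)\leq h(r)F(r)=\frac{h(r)\langle B_xe,e\rangle}{\sin r}.
$$
Note that $(|J|^2/\sin^2t)'=-2F/\sin^2t$. Integrating by parts against $d(1-\cos t)$, we find
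$$
\int_0^r\frac{|J|^2}{\sin t}\,dt=\frac{|J(r)|^2}{1+\cos r}+2\int_0^r\frac{F\,dt}{1+\cos t}\leq\frac{1+2h(r)\langle B_xe,e\rangle}{1+\cos r}.
$$
By the Cauchy--Schwarz inequality, $L^2$ is at most $1-\cos r$ times this integral.
\end{proof}

We need two bounds for the skew-symmetric endomorphism $R(X,Y)$, where $X,Y$ are orthonormal. The difference between $R$ and the tensor of constant curvature $1$ has sectional curvature in $[0,\kappa^2-1]$. By polarization, there is a universal constant $C_0$ with
$$
\|R(X,Y)\|\leq\Lambda:=1+C_0(\kappa^2-1).
$$
Berger's inequality \cite{Be} states that
$$
|R(X,Y,Z,W)|\leq b:=\tfrac23(\kappa^2-1)
$$
for orthonormal $X,Y,Z,W$. Hence the compression of $R(X,Y)$ to $\{X,Y\}^\perp$ has operator norm at most $b$. Adding the two remaining rows and columns, we see that the Hilbert--Schmidt norm satisfies $|R(X,Y)|^2\leq nb^2+4\Lambda^2$.

For a unit vector $v\in T_xM$, let $Z_v$ be its extension to $B(x,\iota)$ by parallel transport along radial geodesics. Differentiating the transport equation gives $\nabla_eZ_v=\Omega(e)Z_v$. Up to sign, the skew-symmetric endomorphism $\Omega(e)$ is $\int_0^rR(\gamma',J)\,dt$, computed in a parallel frame along $\gamma$. Consequently
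\begin{equation}\label{holonomy}
\|\Omega(e)\|\leq\Lambda L,\qquad|\Omega(e)|^2\leq(nb^2+4\Lambda^2)L^2 .
\end{equation}

\subsection{The index estimate}

\begin{proof}[Proof of Theorem \ref{main3}]
By \eqref{energy} and \eqref{area}, we have $I_A\leq k\Vol(\Sigma)\,q$, where
$$
q(V)=Q(V)+\frac1{k\Vol(\Sigma)}\int_\Sigma(\dv_\Sigma V)^2\geq-4\sup|V|^2 .
$$
Fix a smooth function $\chi$ with values in $[0,1]$ that equals $1$ on $[0,r_1]$ and $0$ on $[r_2,\infty)$. Let $w$ be either $\bar u+1/4$ or the constant $1$. It is positive for large $n$, and $w$ and $|\nabla w|$ are $O(1)$. For $v\in UM$ with foot point $x$, define the smooth vector field
$$
V_v=w\,\chi(r_x)\,Z_v .
$$
We now let $\E$ denote the average over the Liouville measure. For fixed $x$ and $y\in B(x,\iota)$, the vector $Z_v(y)$ is uniformly distributed on the unit sphere of $T_yM$. Hence $\E\langle V_v,e\rangle^2=O(1/n)$. By Lemma \ref{count}, it suffices to bound $\E\,q(V_v)$ above by a negative constant.

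By Lemma \ref{jacobi}, $L=O(1)$ wherever $\chi\neq0$. Recall also that $r\leq r_1$ with probability $1-O(1/n)$. Since $|Z_v|=1$, it follows from \eqref{holonomy} and \eqref{pinch} that
\begin{align*}
\E|\nabla_eV_v|^2&\leq w_e^2+b^2w^2\,\E(\chi^2L^2)+O(1/n),\\
\E\,R(V_v,e,V_v,e)&\geq w^2-O(1/n).
\end{align*}
For the divergence we have
$$
\dv_\Sigma V_v=\Big\langle\nabla^\Sigma(w\chi)-w\chi\sum_{i=1}^k\Omega(e_i)e_i,\ Z_v\Big\rangle .
$$
Averaging over $v$ produces a factor $1/n$, so
$$
\E(\dv_\Sigma V_v)^2\leq\frac kn\,\Lambda^2w^2\sum_{i=1}^k\E\big(\chi^2L_x(e_i)^2\big)+O(k/n).
$$
Put $\sigma=b^2+\Lambda^2k/n$. Adding these estimates, we obtain
\begin{equation}\label{trace k}
\E\,q(V_v)\leq\int\left\{w_e^2-w^2+\sigma w^2\,\E(\chi^2L^2)\right\}d\mu+O(1/n).
\end{equation}

(1) Here $\kappa=3/2$ and $b^2=25/36<7/10$. If $c$ is small and $1\leq k\leq cn$, then $n$ is large and $\sigma\leq7/10$. Take $w=\bar u+1/4$. Applying \eqref{first} to $X=w\nabla w$ and using \eqref{zeta}, we get
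$$
\int(w_e^2-w^2)\,d\mu=-\int w\Big(\zeta+\frac14\Big)\,d\mu .
$$
Write $a=\cos\rho\in[0,1]$. Since $2h(\rho)\leq2h(\pi/2)=3\sqrt2$, the estimate \eqref{L} gives
$$
\E(\chi^2L^2)\leq\frac{1-a}{1+a}\,(1+3\sqrt2\,\zeta)+O(n^{-1/2}).
$$
The inequality $16a^2-7a+1>0$ is equivalent to
$$
\Big(a+\frac14\Big)\frac{1-a}{1+a}<\frac5{16}.
$$
Therefore \eqref{trace k} and \eqref{mean} yield
\begin{align*}
\E\,q(V_v)&\leq\int w\Big\{\frac7{32}(1+3\sqrt2\,\zeta)-\zeta-\frac14\Big\}\,d\mu+O(n^{-1/2})\\
&\leq-\frac1{128}+O(n^{-1/2}),
\end{align*}
where we used $21\sqrt2<32$. This proves (1).

(2) Take $w=1$. By \eqref{trace k}, the first bound in Lemma \ref{jacobi}, and $\rho\leq\pi/2$,
$$
\E\,q(V_v)\leq(b^2+\theta\Lambda^2)\,\frac{\tan^2(\kappa\pi/4)}{\kappa^2}-1+O(n^{-1/2}).
$$
The first term tends to $\theta$ as $\kappa\to1$. Fix $\kappa\in(1,2)$ so that it is less than $(1+\theta)/2$, and then take $n$ large.
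\end{proof}

\begin{rem}
The proofs of Theorems \ref{main1}(2) and \ref{main3} use only \eqref{first} and \eqref{area} for smooth ambient vector fields. They therefore apply to nonzero stationary varifolds, with the index counted among ambient vector fields as in \cite{LS}.
\end{rem}

\section{Appendix}

The following lemma converts a negative average into an index bound.

\begin{lem}\label{count}
Let $\mathcal X$ be a compact metric space with a Borel probability measure. Let $\{V_\omega\}_{\omega\in\mathcal X}$ be smooth vector fields on $M$ that depend continuously on $\omega$ in $C^1$. Let $q$ be a $C^1$-continuous quadratic form on vector fields with $q(V)\geq-4\sup|V|^2$. Suppose that, for some $\varepsilon,\tau>0$,
$$
\E\,q(V_\omega)<-\varepsilon\qquad\text{and}\qquad\E\langle V_\omega,e\rangle^2<\tau\quad\text{for all }e\in UM .
$$
Then $q$ is negative definite on a space of smooth vector fields of dimension at least $\varepsilon/(4\tau)$.
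\end{lem}

\begin{proof}
By uniform continuity on $\mathcal X\times UM$, both strict inequalities persist for a finitely supported probability measure, say with weights $p_j$ at $\omega_1,\dots,\omega_l$. For $a\in\mathbb R^l$ put $Ta=\sum_ja_j\sqrt{p_j}\,V_{\omega_j}$. The Cauchy--Schwarz inequality gives $\langle Ta,e\rangle^2\leq\tau|a|^2$ for all $e\in UM$, that is, $\sup|Ta|^2\leq\tau|a|^2$.

So every eigenvalue of $q\circ T$ is at least $-4\tau$, while its trace is less than $-\varepsilon$. There are therefore at least $\varepsilon/(4\tau)$ negative eigenvalues. The map $T$ is injective on the sum of the corresponding eigenspaces.
\end{proof}

The Appendix of \cite{CH} records that the product of the round $\S^3$ with a circle contains no stable minimal surface. The same projection argument extends Theorem \ref{main1} to products.

\begin{prop}
Let $M$ be as in Theorem \ref{main1}. Then every closed branched minimal surface in the Riemannian product $M\times\S^1$ has $i_A\geq cn$.
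\end{prop}

\begin{proof}
Write the conformal harmonic map as $(f_1,f_2)$. The map $f_1$ into $M$ is harmonic. It is nonconstant, since a nonconstant conformal map cannot take values in a circle. For a vector field $V$ on $M$, the index form of the energy of $(f_1,f_2)$ along $(V,0)$ equals that of $f_1$ along $V$. By the proof of Theorem \ref{main1}, this form is negative definite on a space of dimension at least $cn$. The comparison \eqref{compare} holds in any ambient manifold, and the result follows.
\end{proof}

\end{document}
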